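# Closed-loop equilibria of monotone mean field games: convergence rates without the master equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an $N$-player stochastic differential game with Lasry–Lions monotone interaction. We prove that the law of every closed-loop Nash equilibrium lies within bounded relative entropy of $N$ conditionally independent copies of the mean field equilibrium, uniformly in $N$. This gives the optimal rate $N^{-1/2}$ for empirical averages. The costs may depend on entire paths in a merely measurable way, the common noise is arbitrary, and no smallness is assumed. The same method gives polynomial rates for local couplings, Coulomb and Riesz interactions, sparse networks, and Volterra linear-quadratic games. We also determine how much idiosyncratic noise convergence needs. For actions in a set of diameter $D$ and horizon $T$, the threshold for approximate equilibria is $\sigma_N^2\log N=D^2T/2$.

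## 1. Introduction

Abi Jaber, Neuman and Voß [1] solve a class of non-Markovian linear-quadratic games and prove a rate of convergence to the mean field limit. Their equilibria are open-loop: nobody reacts when a player deviates. The central form of the convergence problem concerns closed-loop equilibria, where players observe one another and can retaliate. As [1] notes, the general results on this problem rely on idiosyncratic noise.

### Best previous results

- **Without rates.** Lacker [17], Lacker and Le Flem [18] and Djete [9] prove convergence by compactness, without monotonicity.
- **Rates for Markovian games.** Cardaliaguet, Delarue, Lasry and Lions [6] obtain rates from a smooth solution of the master equation. Mou and Zhang [21] reduce the regularity needed. Arnese and Lacker [3] obtain sharp bounds on marginals under more regularity. Cirant and Redaelli [8], Cirant, Jackson and Redaelli [7], and Jackson and Mészáros [15] use estimates on the Nash system instead. All these works need Markovian data that are regular in the state.
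- **Rates for non-Markovian games.** Possamaï and Tangpi [22] obtain rates under smallness or dissipativity conditions.
- **Local couplings.** For interaction range $h=(\log N)^{-b}$ with $b<1/(6d(2d+15))$, Cardaliaguet [5] obtains a logarithmic rate. Djete [10] proves convergence without a rate when $Nh^d\to\infty$, for bounded coefficients.
- **Networks.** On $n$-regular graphs, the closed-loop result of [7] requires $n\gg\sqrt N$. The authors ask whether their condition can be relaxed.

### What is new

Theorem 1 removes the Markov property and all regularity in the state from the quantitative Lasry–Lions theory. It applies to all path-dependent, asymmetric and approximate equilibria.

Theorem 2 replaces the logarithmic rate of [5] by a polynomial one, throughout the range $Nh^d\to\infty$. Theorem 3 treats the unregularized interactions $|x|^{-s}$, $0<s<d$, for which I know of no earlier general closed-loop rate. Theorem 4 allows arbitrarily slowly growing degrees in monotone network games. Theorem 5 gives the noise threshold, including its constant. Theorem 6 proves closed-loop convergence for the games of [1].

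### Method

Let each player in turn test the mean field strategy, and add the $N$ Nash inequalities. If nobody reacted, this would be the uniqueness argument of Lasry and Lions [19]. We show that the total effect of all reactions is at most a constant plus a small multiple of the entropy being estimated.

The orthogonality of the Girsanov densities of different deviations is an idea of Lacker [17]. It parallels the principle that few players can be pivotal [2, 13]. We use the stronger fact that these densities generate multiplicative systems in the sense of Azuma [4].

## 2. Setting and results

### The game

Let $(\Omega^0,P^0)$ and $(\mathcal X,\pi)$ be standard Borel probability spaces with filtrations on $[0,T]$. The second carries a $d$-dimensional Brownian motion $B$. Put
$$\Omega=\Omega^0\times\mathcal X^N,\qquad P^\circ=P^0\otimes\pi^{\otimes N}.$$
Let $(\mathcal F_t)$ be the usual augmentation of the product filtration. All random variables are $\mathcal F_T$-measurable.

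The coordinate $\omega^0$ is the common noise. All data may depend on it, and we usually suppress it. The coordinate $\omega^i$ is the history of player $i$. It contains her initial state, her individual signals and the path $B^i=B(\omega^i)$.

Fix $\sigma>0$. For a progressive process $a$, let $\mathcal E^i(a)$ be the stochastic exponential of $\sigma^{-1}\int a\cdot dB^i$. A profile $\alpha=(\alpha^1,\dots,\alpha^N)$ induces the measure
$$dP^\alpha=\prod_i\mathcal E^i(\alpha^i)_T\,dP^\circ .$$
Under $P^\alpha$ we have $\sigma\,dB^i_t=\alpha^i_t\,dt+\sigma\,dW^i_t$, with independent Brownian motions $W^i$. Strategies are functionals of everybody's observed paths, so this is the closed-loop game. A player's state can be any non-anticipative functional of $(\omega^0,\omega^i)$, for example $\xi^i+\sigma B^i_t+\sigma_0W^0_t$ or a Volterra integral against $\sigma\,dB^i$.

Player $i$ minimizes
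$$J^i(\alpha)=\mathbb E^\alpha\Big[\int_0^TL_t(\omega^i,\alpha^i_t)\,dt+g(\omega^i)+F^i(\omega)\Big].$$
Here $L$ is progressively measurable with values in $\mathbb R\cup\{+\infty\}$. For some $\lambda>0$, the map $a\mapsto L_t(x,a)-\frac\lambda2|a|^2$ is convex and lower semicontinuous. The variable $g$ has moments of all orders.

A *strategy* is a progressive process $a$ such that $\int a\cdot dB^i$ is a BMO martingale and $\int_0^T|L_t(\omega^i,a_t)|\,dt$ has moments of all orders. No uniform bound on these norms is assumed. We use the following standard facts [16]. Exponentials of continuous BMO martingales are true martingales. Their quadratic variations have all moments. By the reverse Hölder inequality, having all moments is the same property under $P^\circ$ and under every $P^\alpha$.

The *regrets* of a profile are
$$\varepsilon_i=J^i(\alpha)-\inf_aJ^i(a,\alpha^{-i}),\qquad \varepsilon=\frac1N\sum_i\varepsilon_i .$$
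Nash equilibria are the profiles with $\varepsilon=0$.

A strategy $\beta^i$ is *distributed* if it depends only on $(\omega^0,\omega^i)$. It defines a random probability measure $\mu^i=\mathcal E^i(\beta^i)_T\,\pi$ on $\mathcal X$, which is the law of $\omega^i$ given $\omega^0$. We compare $\alpha$ with a distributed profile $\beta$ through
$$H_i=\frac1{2\sigma^2}\mathbb E^\alpha\!\int_0^T|\alpha^i_t-\beta^i_t|^2dt,\qquad H=\sum_iH_i=\operatorname{Ent}(P^\alpha\,|\,P^\beta).$$

### The main theorem

Let $m^N=\frac1N\sum_j\delta_{\omega^j}$ and $F^i=F(\omega^i,m^N)$. A *mean field equilibrium* is a distributed strategy $\beta$, with conditional law $\mu$, that is optimal for a single player when $F^i$ is replaced by $F(\omega^i,\mu)$. We write $\beta^i$ for player $i$'s copy.

**Assumption (F).** For all probability measures $m,m'$ on $\mathcal X$,
$$\int\big(F(x,m)-F(x,m')\big)\,(m-m')(dx)\ge0 .$$
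Moreover, $F$ has bounded flat derivatives in $m$ up to order four. That is, there are measurable functions $\partial^kF(x,m,y_1,\dots,y_k)$, $0\le k\le4$, bounded by $\Lambda$, with $\partial^0F=F$ and, for $k\le3$,
$$\partial^kF(x,m',\cdot)-\partial^kF(x,m,\cdot)=\int_0^1\!\!\int\partial^{k+1}F\big(x,m+s(m'-m),\cdot,y\big)\,(m'-m)(dy)\,ds .$$

No continuity in the paths is required. One example is $\int\Gamma(x,y)\,m(dy)$, for any bounded measurable kernel with positive semidefinite symmetric part. Another is $\int_0^T\varphi_t(x)\cdot\Psi(\int\varphi_t\,dm)\,dt$, with $\varphi$ bounded measurable and $\Psi$ smooth and monotone.

**Theorem 1.** *Assume (F), and let $\beta$ be a mean field equilibrium. There is a constant $C$, depending only on $\Lambda$ and $\lambda\sigma^2$, such that for every $N$ and every profile $\alpha$,*
$$H\le C(1+N\varepsilon).$$
*Consequently, for every bounded measurable $\varphi$,*
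$$\mathbb E^\alpha\Big(\int\varphi\,d(m^N-\mu)\Big)^2\le C\|\varphi\|_\infty^2\Big(\frac1N+\varepsilon\Big).\tag{2.1}$$

Both terms in (2.1) have the optimal order, as the case $F=g=0$, $L=|a|^2/2$ with constant drifts shows. Omitting player $i$ from her own empirical measure changes her regret by at most $4\Lambda/N$, so that convention is covered too.

**Proposition 1.** *Assume (F). Suppose that the one-player problem has an optimal strategy whenever $F^i$ is replaced by a bounded function of $(\omega^0,\omega^i)$. Then there is exactly one mean field equilibrium, and the profile $(\beta^1,\dots,\beta^N)$ has regrets at most $C/N$.*

The hypothesis holds, for example, if $L$ is bounded on a compact convex set and infinite outside it. The one-player problem is then solved by a Lipschitz BSDE [12, §5].

### Singular interactions

We say that *actions have diameter $D$* if $L=+\infty$ outside a fixed set of diameter $D$. In Theorems 2 and 3 we assume this, and there is no common noise. The states are $X^i_t=\xi^i+\sigma B^i_t$, with empirical measure $m^N_t$. We write $m_t$ for the density of $X^i_t$ under $P^\beta$.

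For local couplings, take the states in the torus $\mathbb T^d$. Let $f:\mathbb T^d\times[0,\infty)\to\mathbb R$ be Lipschitz and nondecreasing in its second variable. Let $\rho$ be a bounded, even, compactly supported probability density. For $h\le1$, let $\rho_h$ be the periodization of $h^{-d}\rho(\cdot/h)$. As in [5], set
$$n_t=\rho_h*m^N_t,\qquad F^i=\int_0^T\big(\rho_h*f(\cdot,n_t(\cdot))\big)(X^i_t)\,dt .$$

**Theorem 2.** *Let $\beta$ be an equilibrium of the local game, that is, optimal for the interaction cost $\int_0^Tf(X_t,m_t(X_t))\,dt$. Suppose $\sup_t\|m_t\|_{C^\gamma}<\infty$ for some $\gamma\in(0,1]$, and put*
$$r=\frac1{Nh^d}+h^{2\gamma}+\varepsilon .$$
*Then, with $C$ independent of $N$, $h$ and $\alpha$,*
$$\frac HN+\mathbb E^\alpha\!\int_0^T\!\!\int\big(f(x,n_t)-f(x,m_t)\big)(n_t-m_t)\,dx\,dt\le Cr .$$
*If $v^i$ is player $i$'s expected cost given $\mathcal F_0$, and $V^i$ is her mean field value given her initial state, then $\frac1N\sum_i\mathbb E^\alpha|v^i-V^i|\le C(\sqrt r+r)$.*

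The hypotheses hold for the classical solutions considered in [5]. For exact equilibria, the choice $h=N^{-1/(d+2\gamma)}$ gives $r=2N^{-2\gamma/(d+2\gamma)}$. This is the usual rate for estimating a $C^\gamma$ density from independent samples.

**Theorem 3.** *Take the states in $\mathbb R^d$, with a bounded initial density. Let $0<s<d$ and*
$$F^i=\frac1N\sum_{j\ne i}\int_0^T|X^i_t-X^j_t|^{-s}\,dt .$$
*Let $\beta$ be a mean field equilibrium, that is, optimal for the interaction cost $\int_0^T(|\cdot|^{-s}*m_t)(X_t)\,dt$. Then for every $\delta>0$ and every profile,*
$$H/N\le C_\delta\big(N^{-1+s/d+\delta}+\varepsilon\big).$$

### Networks

Here $L$ and $g$ may depend on $i$, and actions need not be bounded.

**Theorem 4.** *Let $F^i=\sum_{j\ne i}\Gamma^{ij}(\omega^i,\omega^j)$, with measurable kernels satisfying $|\Gamma^{ij}|\le w_{ij}$ and $\sum_jw_{ij}\le\Lambda$. Suppose that*
$$\sum_{i\ne j}\iint\Gamma^{ij}\,d\nu^i\,d\nu^j\ge-\delta$$
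*whenever each $\nu^i$ is a difference of two probability measures. Let $\beta$ be a Nash equilibrium within the class of distributed strategies. Then every profile satisfies*
$$H\le C\Big(\sum_{i\ne j}w_{ij}^2+\delta+N\varepsilon\Big),\qquad C=C(\Lambda,\lambda\sigma^2).$$

For example, take identical players and $\Gamma^{ij}=w_{ij}\Gamma$, where $\Gamma$ is symmetric, positive semidefinite and bounded by $1$. Let $w$ be the normalized adjacency matrix of an $n$-regular graph, with least eigenvalue $-\varsigma$. The mean field equilibrium is then a distributed equilibrium, and $\delta=4\varsigma N$ works. Hence
$$H/N\le C(1/n+\varsigma+\varepsilon).$$
On non-bipartite Ramanujan graphs $\varsigma\le2/\sqrt n$, so any diverging degree suffices.

### The noise threshold

**Theorem 5.** *Let $\sigma=\sigma_N$, and let actions have diameter $D$.*

*(a) Assume (F), and let $(\beta,\mu)$ be a mean field equilibrium at noise level $\sigma_N$. The data may depend on $N$, with $\lambda,\Lambda,D,T$ fixed. If $\liminf\sigma_N^2\log N>D^2T/2$, there are $c,C>0$ such that, for large $N$ and every profile,*
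$$\frac{\lambda}{2N}\sum_i\mathbb E^\alpha\!\int_0^T|\alpha^i_t-\beta^i_t|^2dt\le\varepsilon+CN^{-c}.$$
*If $\varepsilon$ decays polynomially, then $\int\varphi\,d(m^N-\mu)\to0$ in $L^2$, uniformly over $|\varphi|\le1$.*

*(b) For each $0<\ell<D^2T/2$ there is a game with a smooth coupling satisfying (F) that has the following property. Whenever $\sigma_N^2\log N\le\ell$, there are profiles with $\max_i\varepsilon_i=O(N^{-c})$ for some $c>0$ along which the convergence in (a) fails.*

### The games of Abi Jaber, Neuman and Voß

In [1], player $i$ minimizes
$$\mathbb E\big[\langle\bar u,\boldsymbol A_1\bar u\rangle+\langle u^i,\boldsymbol A_2u^i\rangle+\langle u^i,(\boldsymbol A_3+\boldsymbol A_4^*)\bar u\rangle-\langle b^i,u^i\rangle-\langle b^0,\bar u\rangle\big].$$
The brackets denote the inner product of $L^2[0,T]$, and $\bar u=\frac1N\sum_ju^j$. The operators $\boldsymbol A_1$, $\boldsymbol A_2-\lambda\,\mathrm{id}$, $\boldsymbol A_3$, $\boldsymbol A_4$ are admissible Volterra operators in the sense of [1]. In particular they are bounded and nonnegative.

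Suppose that $b^i$ is the sum of a bounded common signal and a bounded individual signal. The individual signals are i.i.d. and independent of the common one. Let $b^0$ be bounded and adapted to the common signal. Let $(\hat v^i,\hat\mu)$ be the mean field equilibrium given by the resolvent formulas of [1, §4]. Those formulas and Gronwall's lemma show that it is bounded.

Take each $B^i$ independent of the signals under $P^\circ$. Then $\sigma B^i=\int u^i\,dt+\sigma W^i$ is a noisy public record of player $i$'s trades, and everybody may react to it. Restrict the controls to a bounded interval containing the values of $\hat v^i$.

**Theorem 6.** *Every closed-loop profile $u$ of this game satisfies*
$$\frac1N\sum_i\mathbb E^u\|u^i-\hat v^i\|_{L^2}^2\le C\Big(\frac1N+\varepsilon\Big).$$

## 3. Four lemmas on deviations

Fix a profile $\alpha$ and a distributed profile $\beta$. Write $P=P^\alpha$, $\mathbb E=\mathbb E^\alpha$ and $P^*=P^\beta$.

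For $R\subset\{1,\dots,N\}$, let $Q^R$ be the measure obtained when the players in $R$ switch to $\beta$. Write $Q^i=Q^{\{i\}}$. Put $Z^i=\mathcal E^i(\beta^i)/\mathcal E^i(\alpha^i)$, a continuous $P$-martingale starting at $1$. By Girsanov's theorem,
$$\frac{dQ^R}{dP}=\prod_{j\in R}Z^j_T,\qquad\operatorname{Ent}(P\,|\,Q^R)=H_R:=\sum_{j\in R}H_j .$$
We will often use the entropy inequality
$$\mathbb E\,\Xi\le\frac1s\Big(\operatorname{Ent}(P\,|\,Q)+\log\mathbb E^Qe^{s\Xi}\Big),\qquad s>0.\tag{3.1}$$

In Theorems 1–5, $\beta^i$ is optimal among distributed strategies when $F^i$ is replaced by a bounded function $f^i(\omega^0,\omega^i)$. Set
$$\Delta^i=F^i-f^i,\qquad \mathcal C^i(a)=\int_0^TL_t(\omega^i,a_t)\,dt+g(\omega^i)+f^i .$$
Let $V^i$ be the expectation of $\mathcal C^i(\beta^i)$ in this one-player problem, conditional on the information at time $0$.

**Lemma 3.1 (optimality gap).** *There is a progressively measurable $e^i_t(a)\ge\frac\lambda2|a-\beta^i_t|^2$, with $e^i_t(\beta^i_t)=0$, such that for every profile $\alpha'$,*
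$$\mathbb E^{\alpha'}[\mathcal C^i(\alpha'^i)\mid\mathcal F_0]=V^i+\mathbb E^{\alpha'}\Big[\int_0^Te^i_t(\alpha'^i_t)\,dt\Bigm|\mathcal F_0\Big].\tag{3.2}$$

*Proof.* In the one-player problem under $\beta^i$, take the Kunita–Watanabe decomposition
$$\mathcal C^i(\beta^i)=V^i+\int_0^T\zeta_t\cdot(dB^i_t-\sigma^{-1}\beta^i_t\,dt)+M_T ,$$
where $M$ is a martingale with $M_0=0$ and $[M,B^i]=0$. By the Burkholder–Davis–Gundy inequality, $\int|\zeta|^2dt$ and $\sup|M|$ have all moments.

Adjoining the other, independent, coordinates keeps $M$ a martingale, and $[M,B^j]=0$ for all $j$. By Girsanov's theorem, $M$ is a martingale under every $P^{\alpha'}$. This gives (3.2) with
$$e^i_t(a)=L_t(\omega^i,a)-L_t(\omega^i,\beta^i_t)+\sigma^{-1}\zeta_t\cdot(a-\beta^i_t).$$

This strongly convex function has a unique minimizer $a^*_t$, which has a progressive version. Consider the distributed strategy equal to $a^*_t$ where $|a^*_t|+|L_t(\omega^i,a^*_t)|\le n$, and to $\beta^i_t$ elsewhere. Optimality of $\beta^i$ and (3.2), for all $n$, force $e^i_t(a^*_t)=0$ almost everywhere. Thus $\beta^i_t$ is the minimizer, and strong convexity gives the lower bound. ∎

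Testing the deviation $\beta^i$ and using (3.2) gives the basic inequality
$$\lambda\sigma^2H_i\le\mathbb E\int_0^Te^i_t(\alpha^i_t)\,dt\le\varepsilon_i+\mathbb E^{Q^i}\Delta^i-\mathbb E\Delta^i .\tag{3.3}$$

Let $\mathcal G^R_t$ be the augmentation of $\mathcal F_t\vee\sigma(\omega^0,\omega^R)$, where $\omega^R=(\omega^j)_{j\in R}$. The next two lemmas do not use optimality of $\beta$.

**Lemma 3.2 (deviators are independent).**

*(a) The process $\prod_{l\notin R}\mathcal E^l(\alpha^l)$ is a $(P^\circ,\mathcal G^R)$-martingale. Under $Q^R$, the law of $(\omega^0,\omega^R)$ is $P^0(d\omega^0)\prod_{j\in R}\mu^j(d\omega^j)$.*

*(b) Suppose $|\alpha^i-\beta^i|\le D$ for all $i$. Let $\varphi^i(\omega^0,\omega^i)$ take values in a separable Hilbert space, with $\|\varphi^i\|\le b$, and put $\bar\varphi^i=\int\varphi^i\,d\mu^i$. Then*
$$\mathbb E\Big\|\frac1N\sum_i(Z^i_T\varphi^i-\bar\varphi^i)\Big\|^2\le\frac{b^2e^{D^2T/\sigma^2}}N .$$

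*Proof.* (a) Under $P^\circ$, the $B^l$ with $l\notin R$ are $\mathcal G^R$-Brownian motions. The product is therefore a positive $\mathcal G^R$-local martingale. Its mean is constant, so it is a martingale. In particular its conditional mean given $(\omega^0,\omega^R)$ is $1$, which proves the second claim.

(b) For $i\ne j$, part (a) shows that
$$\mathbb E^{Q^{\{i,j\}}}\langle\varphi^i,\varphi^j\rangle,\qquad\mathbb E^{Q^i}\langle\varphi^i,\bar\varphi^j\rangle,\qquad\mathbb E^{Q^j}\langle\bar\varphi^i,\varphi^j\rangle$$
all equal $\mathbb E\langle\bar\varphi^i,\bar\varphi^j\rangle$. So the summands are orthogonal. Each has second moment
$$\mathbb E\|Z^i_T\varphi^i\|^2-\mathbb E\|\bar\varphi^i\|^2\le b^2\,\mathbb E(Z^i_T)^2\le b^2e^{D^2T/\sigma^2}.\qquad∎$$

A *truncation at level $K\ge1$* is a family of stopping times $\tau_i\le T$ such that $Z^i\le K$ on $[0,\tau_i]$. We write $p_i=Q^i(\tau_i<T)$.

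The next lemma is the main estimate. It bounds the total reaction of a group $R$ to all the other players' deviations by the entropy that the group spends.

**Lemma 3.3 (reaction).** *Fix a truncation at level $K$. For $i\notin R$, let $\psi_i(\omega^0,\omega^R,\omega^i)$ take values in an interval of length $b_i$. Put*
$$\bar\psi_i=\int\psi_i\,\mu^i(d\omega^i),\qquad S=\sum_{i\notin R}\big(\mathbb E^{Q^i}\psi_i-\mathbb E\bar\psi_i\big).$$
*Then*
$$S\le K\Big(H_R\sum_ib_i^2\Big)^{1/2}+\sum_ib_ip_i .\tag{3.4}$$
*If all $b_i$ equal $b$, then also*
$$S\le b\Big(2\sqrt{NKH_R}+KH_R+\sum_ip_i\Big).\tag{3.5}$$

*Proof.* Adding constants and discarding constant terms, we may assume $0\le\psi_i\le b_i$ and $b_i>0$. Define
$$U^i_t=\mathbb E^\circ[\mathcal E^i(\beta^i)_T\,\psi_i\mid\mathcal G^R_t],\qquad Y^i_t=U^i_t/\mathcal E^i(\alpha^i)_t .$$
Then $0\le Y^i\le b_iZ^i$ and $Y^i_T=Z^i_T\psi_i$.

*Step 1: for $I$ disjoint from $R$, the product $\prod_{i\in I}Y^i$ is a $(Q^R,\mathcal G^R)$-martingale.* Multiplying it by the $\mathcal G^R$-density process of $Q^R$ with respect to $P^\circ$ gives
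$$\prod_{j\in R}\mathcal E^j(\beta^j)_T\cdot\prod_{i\in I}U^i_t\cdot\Theta_t,\qquad\Theta=\prod_{l\notin R\cup I}\mathcal E^l(\alpha^l).$$
The first factor is $\mathcal G^R_0$-measurable. Conditioning first on $\mathcal G^{R\cup I}_t$ and using Lemma 3.2(a),
$$\mathbb E^\circ\Big[\Theta_T\prod_IU^i_T\Bigm|\mathcal G^R_t\Big]=\Theta_t\,\mathbb E^\circ\Big[\prod_IU^i_T\Bigm|\mathcal G^R_t\Big]=\Theta_t\prod_IU^i_t .$$
The last equality holds because, given $(\omega^0,\omega^R)$, the variables $U^i_T$ depend on distinct independent coordinates.

*Step 2: stopping.* We claim that, for every $\mathcal G^R$-stopping time $\theta$,
$$\mathbb E^{Q^R}\Big[\prod_IY^i_{\tau_i}\Bigm|\mathcal G^R_\theta\Big]=\prod_IY^i_\theta\quad\text{on }\{\theta\le\min_I\tau_i\}.$$
Use induction on $|I|$, and let $\theta'=\min_I\tau_i$. On the event that $l$ is the least index with $\tau_l=\theta'$, apply the induction hypothesis to $I\setminus\{l\}$ and $\theta'$. This proves the claim for $\theta'$. Step 1 and optional sampling then prove it for $\theta$.

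Take $\theta=0$, and use Step 1 and Lemma 3.2(a) for the set $R\cup I$. We get
$$\mathbb E^{Q^R}\Big[\prod_IY^i_{\tau_i}\Bigm|\omega^0,\omega^R\Big]=\mathbb E^{Q^R}\Big[\prod_IZ^i_T\psi_i\Bigm|\omega^0,\omega^R\Big]=\prod_I\bar\psi_i .\tag{3.6}$$

*Step 3: concentration.* For $0\le y\le Kb_i$, convexity gives $e^{sy}\le1+y(e^{sKb_i}-1)/(Kb_i)$. Multiply these bounds, expand the product and use (3.6):
$$\mathbb E^{Q^R}\Big[e^{s\sum_iY^i_{\tau_i}}\Bigm|\omega^0,\omega^R\Big]\le\prod_i\Big(1+\bar\psi_i\,\frac{e^{sKb_i}-1}{Kb_i}\Big).$$
The right side is the Laplace transform of a sum of independent variables with values in $\{0,Kb_i\}$ and means $\bar\psi_i$. Put $\Xi=\sum_{i\notin R}(Y^i_{\tau_i}-\bar\psi_i)$. Hoeffding's lemma gives
$$\log\mathbb E^{Q^R}e^{s\Xi}\le s^2K^2\sum_ib_i^2/8 .$$
If $b_i=b$ and $sKb\le1$, the inequality $e^x-1-x\le x^2$ on $[0,1]$ gives instead the bound $s^2NKb^2$.

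Apply (3.1) with $Q=Q^R$ and optimize over $s$. In the first case $\mathbb E\Xi\le K(H_R\sum b_i^2)^{1/2}$. In the second, $\mathbb E\Xi\le b(2\sqrt{NKH_R}+KH_R)$.

Finally, $Z^i_T\psi_i\le Y^i_{\tau_i}+b_iZ^i_T1_{\{\tau_i<T\}}$. Hence $S\le\mathbb E\Xi+\sum b_ip_i$. ∎

When the coupling is bounded, small regret supplies a good truncation, even with unbounded actions.

**Lemma 3.4 (truncation).** *Suppose $|\Delta^i|\le A$ for all $i$. For every $\eta>0$ there is a truncation at a level $K=K(\eta,A,\lambda\sigma^2)$ with*
$$p_i\le\eta H_i+K\varepsilon_i .$$

*Proof.* Let $G_t=\mathbb E[\int_t^Te^i_s(\alpha^i_s)\,ds\mid\mathcal F_t]$, and let
$$\theta=\inf\{t:G_t>2A+1\}\wedge T .$$
Consider the deviation that follows $\alpha^i$ until $\theta$ and $\beta^i$ afterwards. Its measure agrees with $P$ on $\mathcal F_\theta$. By (3.2) it gains at least $\mathbb E[(G_\theta-2A)1_{\{\theta<T\}}]$. Therefore
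$$P(\theta<T)\le\varepsilon_i .$$

Let $s_k$ be the first time $Z^i$ equals $2^k$, and $\infty$ if there is none. The relative entropy of a Bernoulli$(q)$ law with respect to a Bernoulli$(2q)$ law is
$$\phi(q)=-q\log2+(1-q)\log\frac{1-q}{1-2q}.$$
We have $\phi(q)\ge(1-\log2)q$, and $\phi(q)\to\infty$ as $q\uparrow\frac12$.

Since $Q^i(s_1<\theta)=2P(s_1<\theta)$, the data processing inequality gives $\phi(P(s_1<\theta))\le H_i$. Hence $Q^i(s_1<\theta)\le7H_i$.

On $\{s_k<\theta\}$, put $q=P(s_{k+1}<\theta\mid\mathcal F_{s_k})$. The same conditional probability under $Q^i$ is $2q$. Conditional data processing gives
$$\phi(q)\le\frac1{2\sigma^2}\mathbb E\Big[\int_{s_k}^T|\alpha^i_t-\beta^i_t|^2dt\Bigm|\mathcal F_{s_k}\Big]\le\frac{G_{s_k}}{\lambda\sigma^2}\le\frac{2A+1}{\lambda\sigma^2}.$$
So $2q\le c$, for a constant $c=c(A,\lambda\sigma^2)<1$. By induction, $Q^i(s_k<\theta)\le7c^{k-1}H_i$.

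Choose $k$ with $7c^{k-1}\le\eta$, and set $K=2^k$ and $\tau_i=\theta\wedge s_k$. Then
$$p_i\le Q^i(s_k<\theta)+\mathbb E\big[Z^i_\theta1_{\{\theta<T,\ \theta\le s_k\}}\big]\le\eta H_i+K\varepsilon_i .\qquad∎$$

## 4. Proof of the main theorem

In this section $C_0$ denotes a universal constant that may change from line to line. The norm of a signed measure is the total mass of its variation.

Lemma 3.3 handles couplings that are polynomial in $m$. We first show that $F$ is close to such a coupling. For $k\ge2$, define
$$F_k(x,m)=\int F\Big(x,\frac1k\sum_{l=1}^k\delta_{y_l}\Big)\,m^{\otimes k}(dy),\qquad r=F-F_k .$$

**Lemma 4.1.** *Under (F), $|r|\le2\Lambda/k$. Consider $r(x,\frac1N\sum_j\delta_{y_j})$ as a function of $y_1,\dots,y_N$. Changing one point changes it by at most $4\Lambda/N$. Its mixed second differences in two distinct points are at most $28\Lambda/(kN^2)$.*

*Proof.* Let $m_k$ be the empirical measure of $k$ independent samples $Y_l$ from $m$. If a function $G$ has two flat derivatives bounded by $c$, then
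$$|\mathbb EG(m_k)-G(m)|\le2c/k .\tag{4.1}$$
Indeed, replace the terms $m/k$ by $\delta_{Y_l}/k$ one at a time. At each step the first-order term has mean zero, and the remainder is at most $\frac c2(2/k)^2$. Taking $G=F(x,\cdot)$ proves the first claim.

Let $\nu=\delta_y-\delta_{y'}$ and $\nu'=\delta_z-\delta_{z'}$. The function $F(x,\cdot)$ is $\Lambda$-Lipschitz. The derivative of $F_k$ in direction $\nu$ is $k$ times an average of increments of $F$ along $\nu/k$, so it is at most $2\Lambda$. This proves the second claim.

Now put $G(m)=\iint\partial^2F(x,m,\cdot,\cdot)\,d\nu\,d\nu'$. This function and its first two flat derivatives are bounded by $4\Lambda$. The mixed difference of $F$ at $m$ with steps $h\nu$, $h\nu'$ equals
$$\int_0^h\!\!\int_0^hG(m+s\nu+t\nu')\,ds\,dt .$$
The mixed derivative of $F_k$ at $m$ is $k(k-1)$ times the mean of such a difference, with $h=1/k$ and base point $\frac1k(\delta_{y'}+\delta_{z'}+\sum_{l\ge3}\delta_{Y_l})$. It therefore equals $1-1/k$ times an average of $G$ over measures within $4/k$ of $m_k$. By (4.1), it differs from $G(m)$ by at most $(4+16+8)\Lambda/k$. Integrating over a square of side $1/N$ proves the last claim. ∎

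The next lemma follows the martingale proof, due to Lim, Lu and Nolen [20], of an estimate of Jabin and Wang [14].

**Lemma 4.2.** *Let $f$ be a bounded function of independent variables $y_1,\dots,y_N$, with mixed second differences at most $c/N^2$. Put*
$$f_2=f-\mathbb Ef-\sum_j\big(\mathbb E[f\mid y_j]-\mathbb Ef\big).$$
*Then $\mathbb E\exp\big(N|f_2|/(C_0c)\big)\le2$.*

*Proof.* We have $f_2=\sum_jd_j$, with martingale differences
$$d_j=\mathbb E[f\mid y_1,\dots,y_j]-\mathbb E[f\mid y_1,\dots,y_{j-1}]-\mathbb E[f\mid y_j]+\mathbb Ef .$$
For fixed $y_j$, the variable $d_j$ has mean zero. Changing one $y_l$ with $l<j$ changes $d_j$ by an average of mixed second differences, hence by at most $c/N^2$. McDiarmid's inequality gives $\|d_j\|_p\le C_0\sqrt p\,cN^{-3/2}$.

For $p\ge2$, Rio's inequality [23] states that martingale differences satisfy $\|\sum d_j\|_p^2\le(p-1)\sum\|d_j\|_p^2$. Hence $\|f_2\|_p\le C_0pc/N$. Summing the exponential series finishes the proof. ∎

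### Proof of Theorem 1

*Step 1: monotonicity.* For bounded $\Phi(x;\omega)$, define the linear functional
$$\mathcal R(\Phi)=\sum_i\Big(\mathbb E^{Q^i}\Phi(\omega^i;\omega)-\mathbb E\int\Phi(x;\omega)\,\mu(dx)\Big).$$
By Lemma 3.2(a), it vanishes on functions of $(\omega^0,x)$ alone. Here $\Delta^i=F(\omega^i,m^N)-F(\omega^i,\mu)$, so
$$\sum_i\big(\mathbb E^{Q^i}\Delta^i-\mathbb E\Delta^i\big)=\mathcal R\big(F(\cdot,m^N)\big)-N\,\mathbb E\!\int\big(F(x,m^N)-F(x,\mu)\big)\,(m^N-\mu)(dx).$$
Summing (3.3) and using monotonicity,
$$\lambda\sigma^2H\le N\varepsilon+\mathcal R\big(F(\cdot,m^N)\big).\tag{4.2}$$

Fix $\eta>0$ and take the truncation of Lemma 3.4 with $A=2\Lambda$. Then
$$p:=\sum_ip_i\le\eta H+KN\varepsilon .$$

*Step 2: polynomials.* Suppose that
$$\Phi(x;\omega)=N^{-k}\sum_{j_1,\dots,j_k}\Gamma(x,\omega^{j_1},\dots,\omega^{j_k}),$$
where $\Gamma$ takes values in an interval of length $b$. For each multi-index, apply (3.4) with $R=\{j_1,\dots,j_k\}$. The omitted terms $i\in R$ contribute at most $kb$. The average of $H_R$ over multi-indices is at most $kH/N$. By Jensen's inequality,
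$$\mathcal R(\Phi)\le b\big(k+K\sqrt{kH}+p\big).\tag{4.3}$$
This applies to $F_k(x,m^N)$ with $b=2\Lambda$.

*Step 3: the remainder.* For fixed $(\omega^0,x)$, decompose $r(x,m^N)$ under $\mu^{\otimes N}$ as in Lemma 4.2:
$$r(x,m^N)=r_0(x)+\frac1N\sum_jr_1(x,\omega^j)+r_2(x;\omega).$$
By Lemma 4.1, the functions $r_0,r_1,r_2$ are bounded by $C_0\Lambda$. The first term contributes nothing to $\mathcal R$. The second is covered by (4.3) with degree $1$.

To treat $r_2$, adjoin a point $y$ whose conditional law given $\omega$ is $\mu$, under both $P$ and $P^*$. The relative entropy is still $H$. Let $\omega^{i\to y}$ denote $\omega$ with $\omega^i$ replaced by $y$, and consider
$$r_2(y;\omega)\qquad\text{and}\qquad r_2(\omega^i;\omega^{i\to y}).$$
Under $P^*$, given $\omega^0$, the $N+1$ arguments of each are independent with law $\mu$. Lemmas 4.1 and 4.2 and inequality (3.1) give
$$\mathbb E|r_2(y;\omega)|+\mathbb E|r_2(\omega^i;\omega^{i\to y})|\le\frac{C_0\Lambda(H+1)}{kN}.$$
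By Lemma 4.1, $|r_2(\omega^i;\omega)-r_2(\omega^i;\omega^{i\to y})|\le C_0\Lambda/N$. Since $Z^i_T\le K$ on $\{\tau_i=T\}$,
$$\mathbb E^{Q^i}|r_2(\omega^i;\omega)|\le K\,\mathbb E|r_2(\omega^i;\omega)|+C_0\Lambda p_i .$$
Together these bounds give
$$\mathcal R(r_2)\le C_0\Lambda\big(KH/k+K+p\big).$$

*Step 4: absorption.* Inserting the bounds in (4.2),
$$\lambda\sigma^2H\le N\varepsilon+C_0\Lambda\Big(k+K+K\sqrt{kH}+\frac{KH}k+\eta H+KN\varepsilon\Big).$$
First choose $\eta=\lambda\sigma^2/(4C_0\Lambda)$. This fixes $K$. Then choose $k\ge2$ with $k\ge4C_0\Lambda K/(\lambda\sigma^2)$. The two terms linear in $H$ on the right are now at most $\lambda\sigma^2H/2$ in total. Since $H<\infty$, Young's inequality gives $H\le C(1+N\varepsilon)$.

Finally, under $P^*$ Hoeffding's inequality gives
$$\mathbb E^*\exp\Big(\frac{N}{C_0\|\varphi\|_\infty^2}\Big(\int\varphi\,d(m^N-\mu)\Big)^2\Big)\le2 .$$
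By (3.1),
$$\mathbb E\Big(\int\varphi\,d(m^N-\mu)\Big)^2\le C_0\|\varphi\|_\infty^2\,\frac{H+1}N,\tag{4.4}$$
which proves (2.1). ∎

### Proof of Proposition 1

We use the method of continuation. Let $s\in[0,1]$. Let $\mu,\mu'$ be equilibria for the couplings $f+sF$ and $f'+sF$, where $f,f'$ are bounded functions of $(\omega^0,x)$. Apply (3.2) to each equilibrium strategy in the other's problem, and add. Monotonicity and Pinsker's inequality give
$$\lambda\sigma^2\,\mathbb E\|\mu-\mu'\|^2\le\lambda\sigma^2\,\mathbb E\big[\operatorname{Ent}(\mu|\mu')+\operatorname{Ent}(\mu'|\mu)\big]\le\mathbb E\int(f-f')\,d(\mu'-\mu).$$
Taking $f=f'$ proves uniqueness.

Suppose equilibria exist at parameter $s$ for every bounded $f$. This is true for $s=0$. Map a random measure $\nu$ to the equilibrium for $f+\delta F(\cdot,\nu)+sF$. We work in the space of random probability measures absolutely continuous with respect to $\pi$, which is complete for the norm $(\mathbb E\|\cdot\|^2)^{1/2}$. By the displayed inequality the map is Lipschitz with constant $\delta\Lambda/(\lambda\sigma^2)$. For $\delta<\lambda\sigma^2/\Lambda$ it has a fixed point, which is an equilibrium at parameter $s+\delta$. Finitely many steps reach $s=1$.

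For the regrets, work under $P^*$ given $(\omega^0,\omega^i)$. By (4.1), $\Delta^i$ has mean at most $4\Lambda/N$ in absolute value. Changing any other $\omega^j$ changes it by at most $2\Lambda/N$. Hence $J^i(\beta)\le\mathbb EV^i+C/N$.

For any deviation $a$, with measure $P'$, use (3.2), (3.1) and the bounded differences inequality:
$$J^i(a,\beta^{-i})-\mathbb EV^i\ge\lambda\sigma^2\operatorname{Ent}(P'|P^*)+\mathbb E^{P'}\Delta^i\ge-\lambda\sigma^2\log\mathbb E^*e^{-\Delta^i/(\lambda\sigma^2)}\ge-\frac CN .\qquad∎$$

## 5. Singular, network and Volterra interactions

### Proof of Theorem 2

Brackets and norms are those of $L^2(\mathbb T^d)$. Let $\Lambda>0$ be a Lipschitz constant of $f$, and put $q_t=f(\cdot,n_t)-f(\cdot,m_t)$. Since $f$ is nondecreasing and Lipschitz,
$$I:=\mathbb E\int_0^T\langle q_t,n_t-m_t\rangle\,dt\ge\frac1\Lambda\,\mathbb E\int_0^T\|q_t\|^2dt .$$
Because $f(\cdot,m_t)$ is uniformly $C^\gamma$,
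$$\Delta^i=\int_0^T(\rho_h*q_t)(X^i_t)\,dt+\chi^i,\qquad|\chi^i|\le Ch^\gamma .$$
By Pinsker's and Young's inequalities,
$$|\mathbb E^{Q^i}\chi^i-\mathbb E\chi^i|\le Ch^\gamma\sqrt{H_i}\le\tfrac12\lambda\sigma^2H_i+Ch^{2\gamma}.$$

Put $\tilde n_t=\frac1N\sum_iZ^i_T\,\rho_h(\cdot-X^i_t)$. The first part of $\Delta^i$ contributes the following to the average of (3.3):
$$\mathbb E\int_0^T\langle q_t,\tilde n_t-n_t\rangle\,dt=\mathbb E\int_0^T\langle q_t,\tilde n_t-m_t\rangle\,dt-I\le\frac\Lambda2\,\mathbb E\int_0^T\|\tilde n_t-m_t\|^2dt-\frac I2 .$$
Lemma 3.2(b) gives $\mathbb E\|\tilde n_t-\rho_h*m_t\|^2\le C/(Nh^d)$. Also $\|\rho_h*m_t-m_t\|\le Ch^\gamma$. Therefore
$$\frac1N\sum_i\mathbb E\int_0^Te^i_t(\alpha^i_t)\,dt+I\le Cr ,$$
which proves the first claim.

By (3.2), $v^i-V^i=\mathbb E[\int_0^Te^i_t(\alpha^i_t)\,dt+\Delta^i\mid\mathcal F_0]$. The functions $q_t$ and $n_t-m_t$ have the same sign, so
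$$\langle|q_t|,n_t\rangle\le\langle|q_t|,m_t\rangle+\langle q_t,n_t-m_t\rangle .$$
Hence $\frac1N\sum_i\mathbb E|\Delta^i|\le C\sqrt I+I+Ch^\gamma$, which proves the second claim. ∎

In [5], player $i$ is omitted from her own empirical measure. This changes each regret by $O(1/(Nh^d))$, so the same bounds hold.

### Proof of Theorem 3

Write
$$|x|^{-s}=c_s\int_0^\infty t^{-1-s/2}e^{-|x|^2/t}\,dt=W_h(x)+S_h(x),$$
where $W_h$ is the part $t\ge h^2$. It is a mixture of Gaussians, so $W_h(x-y)=\langle\varphi(x),\varphi(y)\rangle$ in a separable Hilbert space, with $\|\varphi\|^2=W_h(0)=Ch^{-s}$. By scaling, $\|S_h\|_{L^p}=C_ph^{d/p-s}$ for $1<p<d/s$.

Take any profile, and remove the drifts of players $i$ and $j$ only. Since actions are bounded, this change of measure has moments of every order bounded independently of $N$. By Lemma 3.2(a), with $0$ in place of $\beta$, the difference $X^i_t-X^j_t$ then has a uniformly bounded density. Hölder's inequality shows that $S_h(X^i_t-X^j_t)$ has expectation at most $C\|S_h\|_{L^p}$ under the original profile. The same argument for one player gives $S_h*m_t\le C\|S_h\|_{L^p}$. In particular $f^i$ is bounded.

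Put $u_t=\int\varphi\,d(m^N_t-m_t)$. Then $\Delta^i$ equals $\int_0^T\langle\varphi(X^i_t),u_t\rangle\,dt$, up to an error whose absolute mean under any profile is at most $C(h^{d/p-s}+h^{-s}/N)$. Put
$$\tilde u_t=\frac1N\sum_iZ^i_T\varphi(X^i_t)-\int\varphi\,dm_t .$$
Averaging (3.3) gives
$$\lambda\sigma^2\frac HN\le\varepsilon+C\Big(h^{d/p-s}+\frac{h^{-s}}N\Big)+\mathbb E\int_0^T\langle\tilde u_t-u_t,u_t\rangle\,dt .$$
The integrand is at most $\|\tilde u_t\|^2/4$, whose mean is at most $Ch^{-s}/N$ by Lemma 3.2(b). The choice $h=N^{-p/d}$ gives the rate $N^{-1+sp/d}$. Take $p$ close to $1$. ∎

### Proof of Theorem 4

Here $f^i=\sum_{j\ne i}\int\Gamma^{ij}(\omega^i,y)\,\mu^j(dy)$ and $|\Delta^i|\le2\Lambda$. Put $\nu^i=\delta_{\omega^i}-\mu^i$. By Lemma 3.2(a),
$$\sum_i\big(\mathbb E^{Q^i}\Delta^i-\mathbb E\Delta^i\big)=\sum_j\sum_{i\ne j}\Big(\mathbb E^{Q^i}\Gamma^{ij}(\omega^i,\omega^j)-\mathbb E\!\int\Gamma^{ij}(x,\omega^j)\,\mu^i(dx)\Big)-\mathbb E\sum_{i\ne j}\iint\Gamma^{ij}d\nu^id\nu^j .$$
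For each $j$, apply (3.4) with $R=\{j\}$ and $b_i=2w_{ij}$, using the truncation of Lemma 3.4. By (3.3) and the Cauchy–Schwarz inequality,
$$\lambda\sigma^2H\le N\varepsilon+\delta+2K\Big(H\sum_{i\ne j}w_{ij}^2\Big)^{1/2}+2\Lambda(\eta H+KN\varepsilon).$$
Take $\eta=\lambda\sigma^2/(4\Lambda)$ and use Young's inequality. ∎

### Proof of Theorem 6

Take $\alpha^i=u^i$ and $\beta^i=\hat v^i$. Put $\boldsymbol A=\boldsymbol A_3+\boldsymbol A_4^*$ and
$$c^i(v)=\langle v,\boldsymbol A_2v\rangle+\langle v,\boldsymbol A\hat\mu-b^i\rangle .$$
The equilibrium of [1] satisfies $\mathbb E^\circ[\hat v^i\mid\omega^0]=\hat\mu$ and the first-order condition
$$\mathbb E^\circ[\nabla c^i(\hat v^i)(t)\mid\mathcal F_t]=0 .$$
As in Lemma 3.2(a), the density of any profile is a martingale in the filtration enlarged by all the signals. So no profile changes the law of the signals, or their conditional law given $\mathcal F_t$. The first-order condition therefore holds under $P$. Expanding the square gives
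$$\mathbb E\,c^i(u^i)-\mathbb E^{Q^i}c^i(\hat v^i)\ge\lambda\,\mathbb E\|u^i-\hat v^i\|^2 .$$

Put $z=\bar u-\hat\mu$. Up to a constant, player $i$'s cost is the expectation of $c^i(u^i)+\langle u^i,\boldsymbol Az\rangle+G$, where
$$G=\langle\bar u,\boldsymbol A_1\bar u\rangle-\langle\hat\mu,\boldsymbol A_1\hat\mu\rangle-\langle b^0,z\rangle,\qquad|G|\le C\|z\| .$$
Replacing $u^i$ by $\hat v^i$ changes $\bar u$, as a function on $\Omega$, by $O(1/N)$. Let $a=\frac1N\sum_i\mathbb E\|u^i-\hat v^i\|^2$. Averaging the Nash inequalities gives
$$\lambda a\le\varepsilon+\frac CN+\mathbb E\Big[\Big\langle\frac1N\sum_iZ^i_T\hat v^i-\hat\mu,\boldsymbol Az\Big\rangle-\langle z,\boldsymbol Az\rangle+\Big(\frac1N\sum_iZ^i_T-1\Big)G\Big].$$
We have $\langle z,\boldsymbol Az\rangle\ge0$. By Lemma 3.2(b), the expectation is at most $CN^{-1/2}(\mathbb E\|z\|^2)^{1/2}$. Conditional independence of the $\hat v^i$ gives $\mathbb E\|z\|^2\le2a+C/N$. Young's inequality finishes the proof. ∎

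## 6. Proof of Theorem 5

### Part (a)

Put $\kappa=D^2T/\sigma_N^2$. For some $\delta\in(0,\frac12)$ and all large $N$, we have $\kappa/2\le(1-2\delta)\log N$. In particular $H_i\le\log N$.

Let $K=N^{1-\delta}$, and let $\tau_i$ be the first time $Z^i$ reaches $K$, capped at $T$. Under $Q^i$ we have $\log Z^i=M+\frac12\langle M\rangle$, for a continuous martingale $M$ with $\langle M\rangle_T\le\kappa\le2\log N$. The exponential martingale inequality gives
$$p_i\le Q^i\big(\sup_tM_t\ge\delta\log N\big)\le N^{-\delta^2/4}.$$

In (4.2), replace $F$ by $F_k$. By Lemma 4.1 this costs at most $4\Lambda N/k$. Repeat Step 2 of the proof of Theorem 1, using (3.5) and $H_R\le k\log N$. We get
$$\lambda\sigma_N^2\frac HN\le\varepsilon+\frac{4\Lambda}k+2\Lambda\Big(\frac kN+2\sqrt{kN^{-\delta}\log N}+kN^{-\delta}\log N+N^{-\delta^2/4}\Big).$$
The choice $k=\lceil N^{\delta/2}\rceil$ proves the estimate.

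Since $\sigma_N^{-2}=O(\log N)$, polynomial decay of $\varepsilon$ implies $H/N\to0$. Then (4.4) gives the convergence. ∎

### Part (b)

We use trigger strategies, as in the folk theorem; see [11] for their use in discrete mean field games. By rescaling time and space, assume $T=1$ and $D=2$, so that $\ell<2$.

*The game.* Take $d=1$, $X^i=\sigma_NB^i$ and $g=0$. Let $L(a)=\frac12(a+1)^2$ on $[-1,1]$, and $+\infty$ elsewhere. Choose $\eta\in(0,\frac14)$ with $(2-4\eta)^2>2\ell$, and put $t_0=1-\eta$. Choose smooth functions as follows:

- $G:\mathbb R\to[-3,0]$ equals $0$ on $(-\infty,1-3\eta]$ and $-3$ on $[1-2\eta,\infty)$;
- $\chi:\mathbb R\to[0,1]$ equals $0$ on $(-\infty,-\eta/2]$ and $1$ on $[\eta/2,\infty)$.

Set
$$F(x,m)=G\big(X_{t_0}(x)\big)+4\int\chi\big(X_1(y)-X_{t_0}(y)\big)\,m(dy).$$
This satisfies (F), since it is affine in $m$ and $F(x,m)-F(x,m')$ does not depend on $x$.

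*The mean field equilibrium.* A mean field player treats the second term of $F$ as a constant. Apart from that constant, using drift $+1$ until $t_0$ and $-1$ afterwards costs at most $2-3+o(1)$. The optimal strategy does at least as well. Since $L\ge0$, this forces
$$\mu(X_{t_0}>1-3\eta)\ge\tfrac13-o(1).\tag{6.1}$$

*The $N$-player profile.* Let $A=\{\max_jX^j_{t_0}>1-3\eta\}$. Everybody uses drift $-1$ until $t_0$. Afterwards everybody uses $+1$ on $A$ and $-1$ off $A$. Gaussian tail bounds give, for some $c>0$,
$$P(A)\le N\exp\Big(-\frac{(2-4\eta)^2}{2\sigma_N^2}\Big)\le N^{-c},\qquad q_N:=\exp\Big(-\frac\eta{8\sigma_N^2}\Big)\le N^{-c}.$$
Hence $J^i(\alpha)\le6P(A)+4q_N\le10N^{-c}$.

Now let player $i$ deviate arbitrarily. Off $A$, her $G$ term vanishes and her other costs are nonnegative. On $A$, the other players use drift $+1$. Her expected cost given $\mathcal F_{t_0}$ is then at least
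$$-3+4(1-1/N)(1-q_N),$$
which is nonnegative for large $N$. So every deviation has nonnegative cost, and $\varepsilon_i\le10N^{-c}$.

However, $m^N(X_{t_0}>1-3\eta)=0$ with probability at least $1-N^{-c}$. By (6.1), convergence fails. ∎

## 7. Scope

The proofs use costs that separate the player's own control from the interaction, except in Theorem 6. They also use drift control and Lasry–Lions monotonicity. They do not cover controlled volatility or general displacement monotone games. The estimates are averages over players, and they do not recover the finer bounds on marginals that [3] obtains for very smooth Markovian data.

Existence of exact closed-loop equilibria for measurable path-dependent data is not addressed. The upper bounds hold for every profile, and Proposition 1 supplies profiles with regret $O(1/N)$. Theorem 5 is sharp for equilibria with polynomially small regret. Whether exact equilibria converge below that threshold is not decided here.

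## References

1. E. Abi Jaber, E. Neuman, M. Voß, *Equilibrium in functional stochastic games with mean-field interaction*, arXiv preprint, June 2023.
2. N. Al-Najjar, R. Smorodinsky, *Pivotal players and the characterization of influence*, J. Econom. Theory 92 (2000).
3. M. Arnese, D. Lacker, *Sharp propagation of chaos for mean field Langevin dynamics, control, and games*, arXiv:2603.10988.
4. K. Azuma, *Weighted sums of certain dependent random variables*, Tôhoku Math. J. 19 (1967).
5. P. Cardaliaguet, *The convergence problem in mean field games with local coupling*, Appl. Math. Optim. 76 (2017); arXiv:1610.06410.
6. P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, *The Master Equation and the Convergence Problem in Mean Field Games*, Ann. of Math. Studies 201, 2019.
7. M. Cirant, J. Jackson, D. F. Redaelli, *A non-asymptotic approach to monotone stochastic differential games with many players*, arXiv:2505.01526.
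8. M. Cirant, D. F. Redaelli, *A priori estimates and large population limits for some nonsymmetric Nash systems with semimonotonicity*, arXiv:2406.10822.
9. M. F. Djete, *Large population games with interactions through controls and common noise: convergence results and equivalence between open-loop and closed-loop controls*, ESAIM Control Optim. Calc. Var. 29 (2023).
10. M. F. Djete, *Non-exchangeable mean field games with moderate interactions and common noise*, arXiv:2605.14901.
11. J. Doncel, N. Gast, B. Gaujal, *Discrete mean field games: existence of equilibria and convergence*, arXiv:1909.01209.
12. N. El Karoui, S. Peng, M. C. Quenez, *Backward stochastic differential equations in finance*, Math. Finance 7 (1997).
13. D. Fudenberg, D. Levine, W. Pesendorfer, *When are nonanonymous players negligible?*, J. Econom. Theory 79 (1998).
14. P.-E. Jabin, Z. Wang, *Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels*, Invent. Math. 214 (2018).
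15. J. Jackson, A. R. Mészáros, *Quantitative convergence for displacement monotone mean field games of controls*, arXiv:2507.17014.
16. N. Kazamaki, *Continuous Exponential Martingales and BMO*, Lecture Notes in Math. 1579, 1994.
17. D. Lacker, *On the convergence of closed-loop Nash equilibria to the mean field game limit*, Ann. Appl. Probab. 30 (2020).
18. D. Lacker, L. Le Flem, *Closed-loop convergence for mean field games with common noise*, Ann. Appl. Probab. 33 (2023).
19. J.-M. Lasry, P.-L. Lions, *Mean field games*, Jpn. J. Math. 2 (2007).
20. T. S. Lim, Y. Lu, J. Nolen, *Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model*, SIAM J. Math. Anal. 52 (2020).
21. C. Mou, J. Zhang, *Wellposedness of second order master equations for mean field games with nonsmooth data*, Mem. Amer. Math. Soc., 2024.
22. D. Possamaï, L. Tangpi, *Non-asymptotic convergence rates for mean-field games: weak formulation and McKean–Vlasov BSDEs*, arXiv:2105.00484.
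23. E. Rio, *Moment inequalities for sums of dependent random variables under projective conditions*, J. Theoret. Probab. 22 (2009).
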